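# The boundary of chaos for smooth interval maps and real polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k\ge3$. We prove that every $C^k$ interval map whose periods are exactly the powers of two is a $C^k$ limit of maps with positive entropy. Nothing is assumed about the critical set. If no flat critical point is recurrent and non-periodic, the map is also a limit of maps with finitely many periods. Both approximations hold for all real analytic maps, and for all real polynomials within their own degree.

## 1. Introduction

An interval map has positive entropy if and only if it has a period that is not a power of two [BF, M]. By Sharkovskii's theorem, a map of zero entropy therefore either has finitely many periods (*finite type*) or has period set $\{2^n:n\ge0\}$ (*type $2^\infty$*).

Hu and Tresser [HT] proved that a stunted sawtooth map of type $2^\infty$ is a limit of stunted sawtooth maps of positive entropy, and also of ones of finite type. They stated the same assertion for real polynomials as Conjecture A, and for $C^k(I,I)$ as Conjecture B.

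**Previous results.** Jiménez López [J] proved Conjecture B for $k=1$. In higher smoothness, following work of Sullivan [Su], Smania [Sm] and others, the best result I know is that of Clark and Trejo [CT, Theorems A and C]. They prove both approximations for analytic maps and for $C^k$ maps, $k\ge3$, under these hypotheses:

- there are finitely many critical points and finitely many parabolic cycles;
- near each critical point, $f=f(c)\pm\phi^\ell$ with $\phi$ a $C^k$ diffeomorphism;
- every order $\ell$ is even.

**New results.** Call $c$ a *flat* critical point of $f\in C^k$ if $f'(c)=\dots=f^{(k)}(c)=0$. For $k=\infty,\omega$ this means that all derivatives vanish. Convergence in $C^\omega$ means uniform convergence on a complex neighbourhood of $I$.

**Theorem 1.** *Let $k\in\{3,4,\dots,\infty,\omega\}$, and let $f\in C^k(I,I)$ be of type $2^\infty$.*

*(a) $f$ is a $C^k$ limit of maps with positive entropy.*

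*(b) If no flat critical point of $f$ is both recurrent and non-periodic, then $f$ is a $C^k$ limit of maps of finite type.*

In particular, Conjecture B holds for all real analytic maps.

**Theorem 2 (Conjecture A, in fixed degree).** *A real polynomial of degree $d$ that has type $2^\infty$ on $\mathbb R$ is a limit of real polynomials of degree $d$ with positive entropy on $\mathbb R$. It is also a limit of real polynomials of degree $d$ that have finite type on $\mathbb R$.*

**Corollary.** *For $k\ge3$, the boundary in $C^k(I,I)$ of the set of maps with positive entropy is exactly the set of maps of type $2^\infty$. The interior of the set of maps with zero entropy is exactly the set of maps of finite type.*

Part (a) allows flat, odd-order and infinitely many critical points. Theorem 2 allows odd-order and non-real critical points. I do not settle the case $k=2$, nor part (b) when there is a recurrent non-periodic flat critical point.

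**Method.** Flat points are handled by a direct perturbation. Otherwise we create the required periodic orbit by a perturbation at a deep renormalization level, which need not be $C^k$-small. We then exchange that perturbation for a small polynomial one.

The exchange rests on a transversality estimate for $C^3$ maps that is uniform in the period (Proposition 6). This is the main new tool. It adapts Thurston's contraction of quadratic differentials, used for transversality of holomorphic maps by Tsujii, Epstein, Levin and others; see [T, LSS].

The shortest-interval argument, the analyticity of renormalization limits and the pullback argument are ideas of Sullivan [Su]. As in [CT], we pass from polynomials to analytic maps by means of the complex bounds of [CST].

## 2. Solenoids

A compact set $Z=g(Z)$ has *depth $M$* if, for each level $m\le M$, it is partitioned into compact *blocks* $Z_m^t$, $t\in\mathbb Z/2^m$, whose convex *hulls* $J_m^t$ are disjoint, with
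$$g(Z_m^t)=Z_m^{t+1},\qquad Z_m^t=Z_{m+1}^t\cup Z_{m+1}^{t+2^m}\quad(m<M).$$
We speak of children and siblings in the resulting tree. A *doubling set* is a set of infinite depth. A map with a doubling set has all periods $2^m$. We use two classical facts.

**(F1)** A map with a point of period $2^M$ has an orbit of that period and of depth $M$, a "simple orbit" [BC, Ch. VII].

**(F2)** Let $f$ have zero entropy and let $K$ be an infinite minimal set, which we call a *solenoid*. Then $K$ is covered by nested cycles of disjoint compact intervals $L_m^t$, $t\in\mathbb Z/2^m$, with $f(L_m^t)=L_m^{t+1}$ (Misiurewicz, Smítal; see [R, Ch. 5]).

Thus every solenoid is a doubling set. In zero entropy, every doubling set contains a solenoid. The next lemma is known in substance.

**Lemma 1.** *Let $g_i\to f$ in $C^1$, and let $Z_i$ be $g_i$-invariant sets whose depths tend to infinity. Then a subsequence of $Z_i$ converges in the Hausdorff metric to a doubling set of $f$.*

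*Proof.* Pass to a subsequence along which every block converges. For large $i$, the map $g_i^{2^m}$ exchanges the two children of a level-$m$ block, so its derivative is at most $-1$ somewhere on the hull. It is not monotone there, since otherwise its square would fix an endpoint. So its derivative also vanishes somewhere. By $C^1$ convergence, no limit block is a point.

The limit hulls of one level have disjoint interiors. Suppose two children of a level-$m$ block touch at $x$. Then $f^{2^m}(x)=x$. Hence $x$ is an extreme point of a level-$(m+1)$ block and belongs to both of its children. One of those children is then $\{x\}$, a contradiction. ∎

By (F1) and Lemma 1, every $C^1$ map of type $2^\infty$ has a solenoid, and finite type is a $C^1$-open condition.

**Lemma 2.** *Let $k\le\infty$. If a solenoid $K$ of $f\in C^k(I,I)$ contains a flat critical point $c$, then $f$ is a $C^k$ limit of maps with positive entropy.*

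*Proof.* We may assume $k<\infty$. A *fibre* is a nested intersection of hulls of $K$. Only countably many fibres are nondegenerate. Let $H$ be the fibre of $c$.

Suppose $H=\{c\}$. Let $J\ni c$ be a hull of high level $m$, and put $r=|J|$. On $J$ we have $(f-f(c))^{(i)}=o(r^{k-i})$ for $0\le i\le k$. Take four bump functions $0\le\chi_a\le1$ with disjoint supports in $J$, each attaining $1$, with $\chi_a^{(i)}=O(r^{-i})$. Put $g=f+\sum\chi_a(y_a-f)$, where the $y_a$ alternate between the endpoints of $f(J)$. Then $\|g-f\|_{C^k}=o(1)$ and $g^{2^m}$ has a horseshoe.

Suppose $H\ne\{c\}$. Points of $K\cap H$ are recurrent but never return to $H$. So $K\cap\operatorname{int}H=\emptyset$ and $c\in\partial H$. Let $y=f(c)\pm\delta r^k$, on a side from which $K$ accumulates at $f(c)$. Put $g=f+\chi(y-f)$, where $\chi$ is a bump of scale $r$ supported in $\operatorname{int}H$ within distance $r$ of $c$. Then $\|g-f\|_{C^k}\le C\delta+o(1)$ as $r\to0$, and $g=f$ on $K$.

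The open segment between $f(c)$ and $y$ contains uncountably many points of $K$. It therefore contains a one-point fibre, and hence a whole hull. At the level of that hull, every hull still $g$-covers the next, and the hull of $c$ covers a second one. So $g$ has positive entropy.

In both cases $g(I)\subset I$, by convexity. ∎

## 3. Real bounds

A *system* consists of compact intervals $W_i\subset\{i\}\times\mathbb R$, $i\in\mathbb Z/q$, and a $C^1$ map $g$ on $W=\bigcup W_i$ with $g(W_i)\subset\{i+1\}\times\mathbb R$. Blocks are defined as before, with $t\in\mathbb Z/q2^m$. We write $\mathscr Sg$ for the Schwarzian derivative, and $3J$ for the interval concentric with $J$ and three times as long.

**Lemma 3.** *Let $J^t$, $t\in\mathbb Z/n$, be disjoint nondegenerate compact intervals with $g(J^t)=J^{t+1}$, each meeting a set $Z$. Assume:*

1. *$|W|\le B$ and $\operatorname{dist}(J^t,\partial W)\ge1/B$;*
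2. *on the $1/B$-neighbourhood of $Z$, the map $g$ is $C^3$, has at most $B$ critical points, and satisfies $\mathscr Sg\le B$ off them;*
3. *$\sup_{3J^t\cap W}|g'|\le B|J^{t+1}|/|J^t|$.*

*Then there are $C,\delta>0$, depending only on $B$, such that $|(g^n)'|\le C$ on each $J^t$, and the $\delta|J^t|$-neighbourhood of $J^t$ contains no other $J^{t'}$.*

*Proof.* Let $J^0$ be the shortest interval and put $T_0=3J^0\cap W$. For $1\le i\le2n$, let $T_i$ be the component of $g^{-1}(T_{i-1})$ containing $J^{-i}$. No $T_i$ contains a second interval of the cycle, because $T_0$ does not. Hence any $n$ consecutive $T_i$ cover each point at most three times.

Fix a small $\eta=\eta(B)$. Call $i$ *bad* if $|T_i|\ge\eta$ or $T_i$ contains a critical point. The number of bad indices is bounded, and so is $\sum|T_i|^2$.

At the other indices, $g:T_i\to T_{i-1}$ is a diffeomorphism that contracts cross-ratios by at most a factor $e^{-C|T_i|^2}$. Along a run of such indices, the Koebe principle [MS, §IV.3] pulls definite space around the cycle intervals back to definite space, and bounds the distortion on them.

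Now let $i$ be bad, and suppose $T_{i-1}$ has relative space $\delta'$ on both sides of $J^{-i+1}$. A component of $T_i\setminus J^{-i}$ either reaches $\partial W$ or, by hypothesis 3, has length at least $\min(1,\delta'/B)|J^{-i}|$.

So every $T_i$ has definite space. The bound on $(g^n)'$ follows by multiplying the Koebe estimates and hypothesis 3 around the cycle. ∎

For a critical point $c$ of finite order $\ell$, write $g'(x)=\pm(x-c)^{\ell-1}e^{\alpha(x)}$. Put
$$\varepsilon_g(r)=\max_c\sup_{0<|x-c|\le r}\big(|\alpha(x)-\alpha(c)|+|(x-c)\alpha'(x)|+|(x-c)^2\alpha''(x)|\big),$$
where $c$ runs over the critical points under consideration. For finitely many non-flat critical points of $f\in C^k$, $k\ge3$, Taylor's formula for $f',f'',f'''$ gives $\varepsilon_f(r)\to0$ as $r\to0$. This includes the case $\ell=k$. If $\varepsilon_g(r)$ is small, then $\mathscr Sg<0$ for $0<|x-c|\le r$.

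From now on $f\in C^k$, $k\ge3$, has zero entropy and is extended to a neighbourhood of $I$. A solenoid is *non-flat* if it contains no flat critical point. It then has a neighbourhood with finitely many critical points, all lying in the solenoid.

**Lemma 4.** *If $K$ is a non-flat solenoid, then $\max_t|L_m^t|\to0$, the set $K$ contains a turning point, and no other doubling set contains $K$.*

*Proof.* Lemma 3 applies to the cycles $L_m^t$, with $Z=K$ and $B$ independent of $m$. Indeed, hypothesis 3 holds for short intervals meeting $K$ by non-flatness. It holds for longer ones because their images have length bounded below.

Suppose a nested intersection $H=\bigcap L_m^{t_m}$ is nondegenerate. A point of $K\cap H$ returns arbitrarily close to itself through pairwise disjoint such intersections, whose lengths tend to zero. So for large $m$ the $\delta|H|$-neighbourhood of $H$ contains another $L_m^t$. This contradicts Lemma 3.

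Each cycle contains a turning point, since its return map is not monotone. Hence $K$ contains one.

Let $Z\supset K$ be a doubling set. All but countably many $x\in K$ are interior to every $L_m^t$ containing them and form a one-point fibre of $Z$. So for each $m$, some block of $Z$ lies in some $L_m^t$. Thus $Z\subset\bigcap_m\bigcup_tL_m^t=K$. ∎

For $p\in\{2,3\}$, a *$p$-orbit* of a system is a periodic orbit of some depth $M\ge1$ that contains all the critical points and whose level-$M$ blocks have $p$ points each.

Call $(g,Z)$ *$B$-regular* if the following hold.

- The system $g$ is $C^3$, with $q,|W|\le B$ and $\mathscr Sg\le B$ off the critical points. It has at least one critical point, and at most one in each $W_i$.
- On a non-critical $W_i$, $\|\log|g'|\|_{C^2}\le B$.
- On a critical $W_i$, we have $\ell\le B$, the function $\alpha$ is continuous, and $|\alpha|+|(x-c)\alpha'|+|(x-c)^2\alpha''|\le B$.
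- $Z$ is a $p$-orbit, or a doubling set containing all the critical points, and $\operatorname{dist}(Z,\partial W)\ge1/B$.

Then $g$ maps hulls onto hulls.

A non-flat solenoid $K$ gives a regular pair $(f,K)$. For the $W_i$ take small disjoint neighbourhoods of the hulls of a high level, chosen so that $f(W_i)$ meets no $W_j$ other than $W_{i+1}$. Here $q$ is a power of two.

**Lemma 5.** *For a $B$-regular pair there are $C$ and $\rho\in[3/4,1)$, depending only on $B$, with the following properties.*

*(a) The two children of a hull $J$, and the gap between them, have length at least $|J|/C$. In a last-level hull $J$, the points of $Z$ are at least $|J|/C$ apart. The descendants of $J$ lying $n$ levels below it have total length at most $\rho^n|J|$.*

*(b) For $x\in Z$, we have $\sum_J\min(1,|J|/\operatorname{dist}(J,x))\le C$, summed over the hulls of any one level in the line of $x$.*

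*(c) Let $G$ be a composition of $g$ along consecutive non-critical hulls, rescaled to map $[0,1]$ onto itself. Then $\|\log|G'|\|_{C^2}\le C$ on the $1/C$-neighbourhood of $[0,1]$.*

*Proof.* By Lemma 3, the return map $H$ of $J$ has $|H'|\le C$. It exchanges the two children, so they have comparable lengths. At the last level it permutes the $p$ points cyclically, so their mutual distances are comparable. In either case $H$ moves each endpoint of $J$ by at least $|J|/C$.

The gap contains a fixed point $x$ of $H$. If $e$ is the inner endpoint of a child $J'$, then $|J'|/C\le|H^2(e)-e|\le C|e-x|$. So the gap has length at least $|J|/C$, which gives $\rho$.

Statement (b) follows by grouping the hulls according to their last common ancestor with $x$.

For a non-critical hull $J$, put $s(J)=|J|/\operatorname{dist}(J,c)$ if its $W_i$ contains a critical point $c$, and $s(J)=|J|$ otherwise. The rescaled step from $J$ has $\|\log|g'|\|_{C^2}\le Cs(J)$ on a definite neighbourhood of $[0,1]$. By (b), $\sum s(J)\le C$ at each level. This proves (c).

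It follows that $|(H^2)''|\le C/|J|$ on $J$. On a child $J'$, the derivative $(H^2)'$ vanishes somewhere and has modulus at least $1$ somewhere. Hence $|J'|\ge|J|/C$. ∎

In particular $g$ is injective on $Z$. The preimage in $Z$ of an endpoint of a hull is a turning point or an endpoint of the preceding hull. Therefore:

**(E)** If $Z$ has more than $2q2^m$ points, every endpoint of a level-$m$ hull is $g^t(c)$ for some turning point $c$ and some $1\le t\le2q2^m$.

## 4. Uniform transversality

Let $Z=\{x_t\}$ be a $p$-orbit, with $g(x_t)=x_{t+1}$. Call a real measure $\nu=\sum w_t\delta_{x_t}$ *balanced* if
$$w_t=w_{t+1}g'(x_t)\quad\text{whenever }x_t\text{ is not critical}.$$
We let $\nu$ act on vector fields. Thus $G^*X=(X\circ G)/G'$ and $G_*\delta_x=\delta_{G(x)}/G'(x)$. Write $\|\nu\|_{-i}$ for the norm dual to $C^i(W)$.

For an interval $J$, put
$$\|X\|_J=\sup_J\max\big(|X|/|J|,\ |X'|,\ |J||X''|\big).$$
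Let $\|\nu\|_J$ be the dual norm of the restriction $\nu_J$. These norms are invariant under affine changes of coordinate. Put $a_m=\max_t\|\nu\|_{J_m^t}$.

We regard the points of $Z$ as hulls of level $M+1$. A point with parent $J$ is assigned the length $|J|/4$ and the norm $|w||J|/4$, where $w$ is its weight. For $m>M+1$, put $a_m=0$.

**Proposition 6.** *For each $B$ there are $\varepsilon>0$, $\theta\in(0,1)$ and constants $C_r$, $r>0$, with the following property. Let $(g,Z)$ be $B$-regular, where $Z$ is a $p$-orbit whose level-$0$ hulls have length at least $1/B$. If $\varepsilon_g(r)\le\varepsilon$, then every balanced $\nu$ satisfies*
$$a_m\le C_r\theta^m\|\nu\|_{-2},\qquad \|\nu\|_{-2}\le C_r\|\nu\|_{-3}.$$

*Proof.* We begin with two consequences of Lemma 5.

First, the norms $\|\nu\|_J$ are comparable along any run of non-critical steps, because $g_*\nu_J=\nu_{g(J)}$ at each such step.

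Second, let $J$ have level $m$ and rescale it to length one. On each descendant $J'$ of level $\min(m+L,M+1)$, replace a test field by its first-order Taylor polynomial. The remainder has $J'$-norm $O(|J'|)$, and vanishes if $J'$ is a point. The affine pieces join to a field of $C^3$ norm at most $C_L$. Hence
$$\|\nu\|_J\le C_L\|\nu_J\|_{(C^3(J))^*}+C\rho^La_{m+L}.\tag{1}$$

Let $J_m(x)$ denote the level-$m$ hull containing $x$. Choose $j_0=j_0(B,r)$ so that each critical hull $J_{j_0}(c)$ has $3J_{j_0}(c)\subset W\cap[c-r,c+r]$. Fix $j$ with $j_0\le j\le M$. Steps 1–4 prove
$$\sum_{m\ge j}a_m\le C_0T,\qquad\text{where}\quad T=\sum_{m\ge j}(m-j+1)(\rho^{m-j}+\varepsilon)a_m.\tag{2}$$
The constants in these steps depend only on $B$, provided $\varepsilon$ is below a threshold depending only on $B$.

**Step 1: reduction to siblings.** For $m>j$, let $\beta_m$ be the maximum of $\|\nu\|_S$ over the siblings $S$ of the critical hulls $J_m(c)$.

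Near a critical point $c$, put $v=g(c)$. Write $g=P\circ\phi$, where $P(z)=v+az^\ell$, $\phi(c)=0$ and $\phi'(c)=1$. Integrating the formula for $g'$ gives
$$|\phi'-1|+|(x-c)\phi''|+|(x-c)^2\phi'''|\le C\varepsilon.\tag{3}$$

Let $X(0)=0$ and $\|X\|_{\phi(J_m(c))}\le1$. By (3), $\phi^*X=X'(0)(x-c)+R$, where $R(c)=0$ and $\|R\|_S\le C(\rho^{n-m}+\varepsilon)$ on each sibling $S$ of level $n>m$. Hence
$$|\nu_{J_m(c)}(\phi^*X)|\le\|\nu\|_{J_m(c)}+C\sum_{n>m}(\rho^{n-m}+\varepsilon)\beta_n.\tag{4}$$

Now let $\|X\|_{J_m(v)}\le1$. The field $P^*(X-X(v))$ vanishes at $0$ and has bounded norm, so (4) estimates $\nu_{J_m(v)}(X-X(v))$. To handle the constant $X(v)$, write the mass of $J_m(v)$ as the mass of $J_j(v)$ minus the masses of the images of the siblings of levels $j+1,\dots,m$. We obtain
$$\|\nu\|_{J_m(v)}\le C\Big(\|\nu\|_{J_m(c)}+\rho^{m-j}a_j+\sum_{n>j}\rho^{|n-m|}\beta_n+\varepsilon\sum_{n>m}\beta_n\Big).$$

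Start at a sibling of level $m$ and go once around the cycle, using this inequality at each of the boundedly many critical hulls. Summing the resulting bounds for $a_m$ gives
$$\sum_{m\ge j}a_m\le C\sum_{m>j}\beta_m+CT.\tag{5}$$

**Step 2: quadratic differentials.** For a finitely supported measure $\sigma$, put $Q_\sigma(z)=\int(z-x)^{-1}d\sigma(x)$. For a hull $V$, put
$$N(V)=\int_{\operatorname{dist}(z,V)<|V|}|Q_{\nu_V}|\,dA.$$
This quantity is affinely invariant.

Fix $c$ and let $V=J_j(v)$. Rescale so that $v=0$, $|V|=1$ and $P(z)=\pm z^\ell$. Let $\tilde\nu$ equal $\phi_*\nu_{J_j(c)}$ off $0$, with its weight at $0$ chosen to make its total mass zero. It is supported in $[-1,1]$. Put $Q=Q_{\tilde\nu}$.

The push-forward of $Q$ is $P_*Q(\zeta)=\sum_{P(z)=\zeta}Q(z)/P'(z)^2$. Let $P_*|Q|$ denote the sum of the absolute values of the same terms. Comparing poles and behaviour at infinity gives
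$$P_*\frac1z=0,\qquad P_*\frac1{z-x}=\frac1{P'(x)}\Big(\frac1{\zeta-P(x)}-\frac1\zeta\Big)\quad(x\ne0).$$
Since $\nu$ is balanced, $P_*Q=Q_{\nu_V}-\nu_V(1)/\zeta$. Therefore
$$N(V)\le\int_{|z|<2}|Q|\,dA-\Lambda(c)+Ca_j,\qquad \Lambda(c)=\int_{|\zeta|<2^\ell}\big(P_*|Q|-|P_*Q|\big)\,dA.\tag{6}$$

**Step 3: a lower bound for the cancellation $\Lambda(c)$.** Let $S$ be a sibling of $J_m(c)$, $m>j$. Let $\Omega$ be the complex $\delta|\phi(S)|$-neighbourhood of $\phi(S)$, where $\delta=\delta(B)$ is small. Below, $\omega$ runs over the $\ell$-th roots of unity.

By Lemma 5(a) applied in $V$, the sets $P(\Omega)$ belonging to different siblings are disjoint. For the same reason, $\omega\Omega$ contains no pole of $Q$ when $\omega\ne1$. The contribution of $P(\Omega)$ to $\Lambda(c)$ is
$$\Lambda_S=\int_\Omega\Big(\sum_\omega|Q(\omega z)|-\Big|\sum_\omega\omega^2Q(\omega z)\Big|\Big)dA.$$

Put $\bar a_m=\sum_{n\ge j}\rho^{|n-m|}a_n+\varepsilon\sum_{n>m}a_n$. We claim that for each $\eta>0$ there are $L$ and $C_\eta$ such that
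$$\|\nu\|_S\le C_\eta\Lambda_S+\eta(\bar a_m+a_{m+L}).\tag{7}$$

Take $L$ with $\rho^L$ much smaller than $\eta$. If no $C_\eta$ works, there is a sequence of examples with
$$\bar a_m+a_{m+L}=1,\qquad\|\nu\|_S\ge\eta,\qquad\Lambda_S\to0.$$
Rescale linearly so that $\phi(S)$ has length one. After passing to a subsequence, $\ell$ is constant, $\phi(S)$ converges to an interval or point $S_\infty$, and $\Omega$ converges to a neighbourhood $\Omega_\infty$ of $S_\infty$.

The functions $Q$ are locally uniformly bounded on the connected open set
$$D=(\mathbb C\setminus\mathbb R)\cup(\Omega_\infty\setminus S_\infty)\cup\bigcup_{\omega\ne1}\omega\Omega_\infty.$$
Indeed, a sibling of level $n\le m$ contributes $O(\rho^{m-n}a_n)$, both to $Q$ and to the total mass of $\tilde\nu$. The total mass is zero, so the remaining piece $\phi(J_m(c))$ has mass $O(\bar a_m)$. By (4), applied to $(z-x)^{-1}-z^{-1}$, its contribution to $Q$ is also $O(\bar a_m)$.

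A subsequential limit $Q_\infty$ is holomorphic on $D$. By Fatou's lemma, the numbers $\omega^2Q_\infty(\omega z)$ lie on a common ray for each $z\in\Omega_\infty\setminus S_\infty$. Fix $\omega\ne1$. Either $Q_\infty\equiv0$, or the meromorphic function $Q_\infty(z)/(\omega^2Q_\infty(\omega z))$ is real and hence constant. In both cases $Q_\infty$ extends holomorphically across $S_\infty$.

Contour integration now shows that every moment of $\phi_*\nu_S$ tends to zero. These measures are bounded in $(C^2)^*$, so by compactness they tend to zero in $(C^3)^*$. Inequality (1) also holds in the coordinate $\phi$, which has bounded $C^3$ distortion on $S$. It gives $\limsup\|\nu\|_S\le C\rho^L<\eta$, a contradiction. This proves (7).

Sum (7) over all siblings and insert the result in (5). We have $\sum_{m>j}(\bar a_m+a_{m+L})\le C\sum_{m\ge j}a_m+T$, with $C$ independent of $L$. So a fixed small $\eta$ gives
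$$\sum_{m\ge j}a_m\le C\sum_c\Lambda(c)+CT.\tag{8}$$

**Step 4: an upper bound for the cancellation.** Return to the scale of Step 2. Let $V^-$ be the image of the critical hull that precedes $J_j(c)$ in the level-$j$ cycle. Let $G:V^-\to J_j(c)$ be the intervening diffeomorphic iterate, possibly the identity. We show that
$$\int_{|z|<2}|Q|\,dA\le N(V^-)+CT.\tag{9}$$

Put $h=\phi\circ G$, and rescale $V^-$ to length one so that $h(0)=0$. By (3) and Lemma 5(c), on a definite neighbourhood of $V^-$ we have
$$C^{-1}\le|h'|\le C,\qquad |h'(x)-h'(0)|+|xh''(x)|+|x^2h'''(x)|\le C(\varepsilon+|x|).$$

Choose a smooth complex function $\kappa$ supported in $[-\frac12,\frac12]$, with $\int\kappa=1$ and $\int t\kappa(t)\,dt=i$. Extend functions to the plane by $\hat u(x+iy)=\int u(x+ty)\kappa(t)\,dt$. Put
$$h_0=\hat h,\qquad h_1=\widehat{h'},\qquad \tau(z)=(\varepsilon+|z|)\,|y|/|z|.$$
Then
$$|\bar\partial h_0|+|\partial h_0-h'(x)|+|h_1-h'(x)|\le C\tau,\qquad|\bar\partial h_1|\le C\tau/|z|.\tag{10}$$
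To see this, note that $2\bar\partial\hat u=\int u'(x+ty)(1+it)\kappa\,dt$ and $\int(1+it)\kappa=0$. The first three terms are thus bounded by a constant times the oscillation of $h'$ on $[x-|y|/2,x+|y|/2]$. The last is bounded by a constant times the oscillation of $h''$ when $|y|\le|x|$, and by $C\operatorname{osc}(h')/|y|$ otherwise.

Fix a cutoff $0\le\chi\le1$ that equals one on a thin but definite complex neighbourhood of $V^-$ and is supported in a slightly larger one. By (10), $|h_1|\ge1/C$ there, and $h_0$ is uniformly bi-Lipschitz on the discs $D(z,|y|/4)$.

Let $\mu$ be smooth and supported in $\{|z|<2\}$, with $|\mu|\le1$. Put
$$X(z)=\int\mu(\zeta)\Big(\frac1{\zeta-z}-\frac1\zeta\Big)dA(\zeta).$$
Then $\bar\partial X=-\pi\mu$, and $|X(z)|\le C|z|\log(C/|z|)$ on the bounded region we use. The mean of $|\partial X|$ over a disc of radius $s\le1$ is at most $C\log(2/s)$. For this last bound, use the $L^2$ boundedness of the Beurling transform for the part of $\mu$ in the doubled disc, and estimate the rest pointwise.

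The field $Y=\chi\cdot(X\circ h_0)/h_1$ is Lipschitz and equals $h^*X$ on $V^-$. Since $X(0)=0$ and $\tilde\nu(1)=0$, the Cauchy–Pompeiu formula gives
$$\int\mu Q\,dA=\tilde\nu(X)=\nu_{V^-}(Y)=-\frac1\pi\int Q^-\,\bar\partial Y\,dA,\qquad Q^-=Q_{\nu_{V^-}}.$$
By (10),
$$|\bar\partial Y|\le\pi+C\tau\big(\log(2/|y|)+|(\partial X)\circ h_0|\big)+C|\bar\partial\chi|.$$
On the support of $\bar\partial\chi$ we have $|Q^-|\le Ca_j$. Cover $\operatorname{supp}\chi\setminus\mathbb R$ by discs $D(z,|y|/4)$ whose doubles have bounded overlap. On each disc, $\sup|Q^-|$ is at most a constant times the mean of $|Q^-|$ over its double. Using the mean bound for $\partial X$ and taking the supremum over $\mu$, we get
$$\int_{|z|<2}|Q|\,dA\le N(V^-)+Ca_j+C\int_{\operatorname{dist}(z,V^-)<1}|Q^-|\,\tau\log(2/|y|)\,dA.$$

To estimate the last integral, let $U_J$ be the complex $|J|$-neighbourhood of a hull $J$. Given $z$, descend the tree from $V^-$, stopping at the hulls $J$ with $z\notin U_J$. This gives
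$$|Q^-(z)|\le C\sum_{m=j}^M\ \sum_{J\subset V^-\text{ of level }m}\frac{a_{m+1}}{|J|^2}\mathbf 1_{U_J}(z),$$
except that for $m=M$ the factor $|J|^{-2}$ is replaced by $\sum_{x'\in Z\cap J}(|J||z-x'|)^{-1}$.

On $U_J$ we have $\tau\le C\big(\varepsilon\min(1,|J|/\operatorname{dist}(J,0))+|J|\big)$. Also $\log(2/|J|)\le C(m-j+1)$. By Lemma 5(a,b), the integral is at most $CT$. This proves (9).

Add (6) and (9) over all critical points. The terms $N(\cdot)$ cancel, leaving $\sum_c\Lambda(c)\le CT$. With (8), this proves (2). For $j>M$, inequality (2) is trivial once $C_0\ge1$.

**Step 5: summation.** Put $D_0=C_0((1-\rho)^{-2}+1)$. Choose $\theta<1$ and $L_0$ with $\sum_{i=0}^{L_0}\theta^i\ge D_0+1$, and then require $\varepsilon\le(1-\theta)^2$.

Multiply (2) by $\theta^{-j}$ and sum over $j\ge j_0$. The coefficient of $\theta^{-m}a_m$ is $\sum_{i=0}^{m-j_0}\theta^i$ on the left and at most $D_0$ on the right. Hence
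$$\sum_{m\ge j_0+L_0}\theta^{-m}a_m\le D_0\sum_{m<j_0+L_0}\theta^{-m}a_m\le C_r\|\nu\|_{-2}.$$
The last inequality holds because hulls and gaps of bounded level have lengths bounded below. This is the first assertion.

Finally, (1) at level $0$ gives $\|\nu\|_{-2}\le C_L\|\nu\|_{-3}+CC_r\rho^L\|\nu\|_{-2}$. Taking $L$ large gives the second assertion. ∎

## 5. A perturbation at a deep level

A *normalized cycle* is a family of real polynomials $P_s(z)=v_s+a_s(z-c_s)^{\ell_s}$, $s\in\mathbb Z/b$, $\ell_s\ge2$, together with a doubling set or $p$-orbit that contains all the $c_s$ and has level-$0$ hulls $[0,1]$.

Then $c_s,v_s\in[0,1]$ and $\frac12\le|a_s|\le2^{\ell_s}$. For given degrees these cycles are uniformly regular, so Lemma 5 holds with uniform constants. The *combinatorics* of a cycle consists of the degrees, the signs of the $a_s$, the order of the hulls, and the choice of which hulls are critical.

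**Lemma 7.** *Let $P$ be a normalized cycle with a doubling set $K$.*

*(a) No other normalized cycle has the same combinatorics. The filled Julia set of $P$ carries no nonzero invariant real-symmetric Beltrami coefficient.*

*(b) For $p=2,3$, the cycle $P$ is a limit of normalized cycles $P^M$ of the same degrees with $p$-orbits.*

*Proof.* (a) All critical orbits are dense in the real Cantor set $K$. By Sullivan's theorem and the classification of Fatou components, the basin of infinity is dense.

Let $(P',K')$ have the same combinatorics. By Lemma 5(a), the block-preserving conjugacy $K\to K'$ extends to a uniformly quasisymmetric map of each line. Let $\chi$ be the real-symmetric Böttcher conjugacy between the basins of infinity, with positive derivative at infinity. There is then a real-symmetric $\kappa_0$-quasiconformal map that equals the conjugacy on $K$ and equals $\chi$ near infinity, with $\kappa_0$ independent of $P'$.

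Lift this map repeatedly by $P$ and $P'$, choosing the lifts that are increasing on $\mathbb R$. The lifts exist because they remain equal to the conjugacy on $K$, which contains the critical values. A limit $h$ is $\kappa_0$-quasiconformal and equals $\chi$ on the basin. By density, it is the unique continuous extension of $\chi$.

Suppose the Julia set carried a nonzero invariant symmetric Beltrami coefficient. Multiply it by a real constant to make its norm close to $1$, and integrate it, fixing $0$ and $1$. We obtain a cycle $P'$ with the same combinatorics, and an extension of $\chi$ with dilatation greater than $\kappa_0$. This is impossible. Consequently $h$ is always conformal. It fixes $0$ and $1$, so it is the identity.

(b) Replace each level-$M$ hull by an ordered set of $p$ points, and mark one point in each critical hull. Map each set bijectively to the next, with the monotonicity of $P$, the marks playing the role of the critical points. Mark the leftmost point in every critical hull except one, which we choose to contain a turning point. In that hull:

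- if $p=2$, marking the left or the right point produces the two possible bijections;
- if $p=3$, mark the middle point. It goes to a prescribed end, and the other two points can be mapped in either order.

In each case one of the two choices makes the whole permutation cyclic. Label its points by $t\in\mathbb Z/N$ in dynamical order, with $t=N$ marked. Let $t_s$ be the mark in line $s$.

Consider configurations $(x_t)$ in the prescribed order, with hull $[0,1]$ in each line. Pull a configuration back by
$$y_t=\pm|x_{t+1}-x_{t_s+1}|^{1/\ell_s}\qquad(t\text{ in line }s),$$
where the sign is the side of $t_s$ on which $t$ lies. Then normalize each line affinely. The order is preserved.

Put $D=2\max\ell_s$. The new distance between points $t,t'$ is at least $|x_{t+1}-x_{t'+1}|/D$. If $t$ is marked, it is at least $\frac12|x_{t+1}-x_{t'+1}|^{1/2}$. So for small $\delta$, the pullback preserves the nonempty compact convex set defined by
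$$|x_t-x_{t'}|\ge\delta D^{t-N}\qquad(1\le t\le N,\ t'\ne t\text{ in the same line}).$$
A Brouwer fixed point gives $P^M$. By Lemma 5, every limit of the $P^M$ has a doubling set with the combinatorics of $P$. By (a), that limit is $P$. ∎

We need two published theorems.

**Complex bounds** [CST, Theorem 1.1(2) and Remark (c); see also Theorem 1.2(2)]. Let $H$ be a real analytic self-map of a compact interval, with no critical point on the boundary, that is infinitely renormalizable at a turning point. Then the return map $H^n$ of every sufficiently deep periodic interval around that point extends to a real-symmetric polynomial-like map $H^n:U\to V$ with the same critical points. Critical points of odd order are allowed.

**Straightening** [DH; IK, Theorem A]. A polynomial-like map, or a cycle of such maps, is conjugate near its filled Julia set to a polynomial, or a cycle of polynomials, of the same degrees. The conjugacy is quasiconformal, with zero dilatation on the filled Julia set. For real maps the construction can be made real-symmetric.

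**Proposition 8.** *Let $(f,K)$ be the system of a non-flat solenoid, let $p\in\{2,3\}$, and let $\delta>0$. There are smooth functions $u_n=\sum_cu_{n,c}$ and numbers $r_{n,c}\to0$ such that:*

- *$u_{n,c}$ is supported within $2r_{n,c}$ of $f(c)$, and $|u_{n,c}^{(i)}|\le\delta r_{n,c}^{1-i}$ for $0\le i\le3$;*
- *$(\mathrm{id}+u_n)\circ f$ has a $p$-orbit whose depth tends to infinity.*

*Proof.* **An analytic limit.** Rescale the $b$ level-$n$ hulls containing critical values to $[0,1]$. The first-passage maps between them form a system $F_n=(F_{n,s})_{s\in\mathbb Z/b}$. Each $F_{n,s}$ is a run of non-critical steps followed by one critical step.

Compare each non-critical step on a hull $J$ with a model having the same endpoint values and nonlinearity $g''/g'=(\ell-1)/(x-c)$. If the relevant $W_i$ is non-critical, use the affine model, and put $\alpha=\log|f'|$. After rescaling, the two maps differ by $O(|J|\sup|\alpha'|)$ on a definite neighbourhood of $[0,1]$. The sum of these errors tends to zero with the level, because $(x-c)\alpha'(x)\to0$ as $x\to c$, while $\sum s(J)\le C$ and $\sum|J|\to0$.

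The rescaled models are holomorphic on a fixed complex neighbourhood of $[0,1]$, with derivative $\pm e^{O(s(J))}$. Their compositions therefore form a normal family on a smaller fixed neighbourhood. The rescaled critical steps converge, along subsequences, to power maps.

So along a subsequence, $F_n\to F$ uniformly on a fixed real neighbourhood of $[0,1]$, and the critical points converge. Each $F_s$ is an analytic diffeomorphism followed by a power map. By Lemma 5, $F$ has a doubling set containing its critical points.

**Polynomial-like extension.** Take a high-level hull $J$ of $F$ that occurs long after the most recent critical hull. By (E), its endpoints are high iterates of critical points, so their forward orbits contain no critical point. The complex bounds thus apply to the return map of $J$.

The successive $F$-images of the resulting disc $U$ are mapped properly onto one another. There are no new critical points, so each step is univalent or unicritical exactly as in the real cycle. After shrinking the domains, a deep first-passage system of $F$ is a polynomial-like cycle. That system is itself a limit of systems $F_{n+m}$, so we rename it $F$.

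By straightening, $F=\psi P\psi^{-1}$ near the filled Julia set, where $P$ is a normalized cycle. We take $\psi$ real-symmetric and quasiconformal on each whole plane, fixing $0$ and $1$.

**Perturbing $F$.** Let $P^M\to P$ be given by Lemma 7. Transport the Beltrami coefficient of $\psi$ to the basin of infinity of $P^M$ by Böttcher coordinates, and extend it by zero. Let $\psi_M$ be the solution fixing $0$ and $1$. The coefficient is invariant inside an equipotential of fixed level, so $F^M=\psi_MP^M\psi_M^{-1}$ is holomorphic on the corresponding domain.

The Böttcher coordinates converge, so any limit of the $\psi_M$ has the Beltrami coefficient of $\psi$ on the basin of $P$. Its coefficient on the Julia set is invariant, and so vanishes by Lemma 7(a). Hence $\psi_M\to\psi$, and $F^M\to F$ on a complex neighbourhood of $[0,1]$.

Taking $\ell_s$-th roots, write $F^M_s=A_s\circ F_s\circ B_s$, where $A_s$ is a translation, $B_s$ is analytic, and both tend to the identity. Conjugating by the $B_s$, we find an arbitrarily $C^3$-small $u$ such that $(\mathrm{id}+u)\circ F$ has a $p$-orbit $(y_t)$ arbitrarily close to $[0,1]$. Cut $u$ off in a fixed small neighbourhood of $[0,1]$, and fix it with $\|u\|_{C^3}<\delta/2$.

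**Returning to $f$.** Replace the critical points among the $y_t$ by those of $F_n$. The resulting points form an orbit of $(\mathrm{id}+u)\circ F_n$ up to errors tending to zero. The points $F(y_t)$ are distinct, so these errors can be removed by a change of $u$ that tends to zero in $C^3$.

Undo the rescaling, with $r_{n,c}=|J_n(f(c))|$. By Lemma 5(a), small relative neighbourhoods of the hulls of one level are disjoint. So the perturbation does not affect the intermediate steps, and the new orbit has blocks at all levels up to $n$. Its deeper blocks are diffeomorphic images of those of $(y_t)$. It is therefore a $p$-orbit of depth at least $n$. ∎

## 6. Exchanging it for a small perturbation

**Proposition 9.** *Take finitely many non-flat solenoids of $f$, with disjoint system domains whose union is $W$. Let $A$ be a finite set disjoint from $W$, and let $p\in\{2,3\}$. Then there are a finite-dimensional space $E$ of real polynomials vanishing on $A$, and $\lambda_n\to0$ in $E$, such that $(\mathrm{id}+\lambda_n)\circ f$ has a $p$-orbit in each system.*

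*Proof.* Let $u_n$ be the sum of the perturbations given by Proposition 8 for the several systems. Consider
$$g_{s,\lambda}=(\mathrm{id}+\lambda)\circ(\mathrm{id}+(1-s)u_n)\circ f,\qquad0\le s\le1.$$
In $W$, these maps have the same critical points and orders as $f$.

**Uniformity.** We have $|y-f(c)|^{i-1}|u_{n,c}^{(i)}(y)|\le C\delta$ for $i=1,2,3$. So the chain rule gives
$$\varepsilon_{g_{s,\lambda}}(r)\le\varepsilon_f(r)+C(\delta+\|\lambda\|_{C^3}).$$
On $W$, away from any fixed neighbourhood of the critical points, $u_n\circ f=0$ for large $n$.

Suppose $g=g_{s,\lambda}$ has $p$-orbits. By (E), the endpoints of their level-$0$ hulls are close to the solenoids, and hence away from $\partial W$. Each such hull contains $g^t(c)$ and $g^{t+q}(c)$ for some $t<q$, so its length is bounded below.

Thus all these pairs are $B$-regular for one $B$, whenever $\delta$ and $\lambda$ are small and $n$ is large. Choose $r$, $\delta$ and the bound on $\lambda$ so that Proposition 6 applies. We then have $\|\nu\|_{-2}\le C\|\nu\|_{-3}$ for all balanced $\nu$.

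The unit ball of $C^3(W)$ is precompact in $C^2(W)$, and polynomials vanishing on $A$ are dense in $C^2(W)$. So there is a single finite-dimensional space $E$ of such polynomials, with a Euclidean norm, for which $\|\nu\|_{-2}\le C\|\nu|_E\|$. For $\lambda\in E$ in a sufficiently small fixed ball, this implies
$$\|\nu\|_{-2}\le C\sup_{e\in E,\ |e|\le1}\big|\nu\big(e\circ(\mathrm{id}+\lambda)^{-1}\big)\big|.\tag{11}$$

**The critical relations.** For each critical point $c$, let $c^+=g_{0,0}^{\,t(c)}(c)$ be the next critical point on its $p$-orbit. Put
$$R_c(s,\lambda)=g_{s,\lambda}^{\,t(c)}(c)-c^+.$$
Under a variation $\dot g=X\circ g$,
$$\dot R_c=\sum_{t=1}^{t(c)}(g^{t(c)-t})'(g^tc)\,X(g^tc).$$
Hence, as long as the $p$-orbits persist, each covector $\xi$ satisfies $\xi\cdot\dot R=\nu(X)$ for a balanced $\nu$. This $\nu$ is nonzero if $\xi\ne0$, since its weight at $c^+$ is $\xi_c$. By (11), $D_\lambda R$ is surjective and $\|\nu\|_{-2}\le C|\xi\cdot D_\lambda R|$.

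The variation in $s$ is a sum of fields $X_c$. Each $X_c$ is supported in a ball of radius $Cr_{n,c}$ about $g(c)$, and $|X_c^{(i)}|\le Cr_{n,c}^{1-i}$ for $i\le2$. Let $m\le M$ be maximal such that $J_m(g(c))$ contains all the orbit points in this ball.

By Lemma 5(a), $|J_m(g(c))|\ge r_{n,c}/C$. If $m<M$, then also $|J_m(g(c))|\le Cr_{n,c}$, and so $|\nu(X_c)|\le Ca_m$. If $m=M$, then $|\nu(X_c)|\le Ca_{M+1}$. In both cases $m\to\infty$ uniformly as $n\to\infty$. Proposition 6 now gives
$$|\xi\cdot\partial_sR|\le\kappa_n|\xi\cdot D_\lambda R|\quad\text{for all }\xi,\qquad\text{with }\kappa_n\to0.$$

**Continuation.** By duality, the least-norm solution of $D_\lambda R\,\dot\lambda=-\partial_sR$ has $|\dot\lambda|\le\kappa_n$. Solve this differential equation from $\lambda(0)=0$. Along the solution, $R=0$.

For fixed large $n$, Lemma 5(a) keeps the orbit points uniformly separated. They therefore keep their order and their blocks. They also stay away from $\partial W$, and $|\lambda|\le\kappa_n$. So the solution continues to $s=1$. Take $\lambda_n=\lambda(1)$. ∎

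## 7. Proofs of the theorems

**Lemma 10.** *If a regular system has a $2$-orbit $Z$, then its periodic orbits in $W$ have bounded periods.*

*Proof.* Let $O\ne Z$ be a periodic orbit. Suppose first that $O$ meets a hull, and let $m\le M$ be the deepest level at which it does. Then $O$ lies in the gaps of the level-$m$ hulls, where the gap of a last-level hull means its interior. The map $g$ is monotone on each gap. So $g^{q2^m}$ is monotone on the points of $O$ in one gap, and the period is at most $2q2^m$.

Otherwise $O$ lies in the $2q$ components of the complement in $W$ of the level-$0$ hulls. On each component, $g$ is monotone and sends the inner endpoint into the next hull. So its image meets at most one such component. The itinerary of $O$ thus has period at most $2q$, and $O$ has period at most $4q$. ∎

**Proof of Theorem 1.** The map $f$ has a solenoid. If some solenoid contains a flat critical point, then (a) follows from Lemma 2, and the hypothesis of (b) fails. So assume that all solenoids are non-flat. This is automatic for $k=\omega$.

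By Lemma 4, every doubling set of $f$ is a solenoid. There are only finitely many. Otherwise, by Lemma 1, distinct solenoids would converge to a solenoid $K$. Each of them contains a critical point, while all critical points near $K$ lie in $K$. This contradicts the disjointness of distinct minimal sets.

Apply Proposition 9 to all the solenoids, with $A$ the set of endpoints of $I$ that lie in none of them. Put $g_n=(\mathrm{id}+\lambda_n)\circ f$. Then $g_n\to f$ in $C^k$ on a neighbourhood of $I$.

We need a $g_n$-invariant interval. Enlarge $I$ slightly to $I'$ by moving only the endpoints that lie in a solenoid. Such an endpoint is not periodic and does not map to $A$. If one of them maps to the other, move the first much less than the second. Then $f(I')\subset I'$, the image avoids the moved endpoints, and $f^2(I')\subset I$.

Since $\mathrm{id}+\lambda_n$ fixes $A$, we have $g_n(I')\subset I'$ for large $n$. The interval $I'$ can be taken arbitrarily close to $I$. So, after an affine conjugacy, it suffices to determine the type of $g_n|_{I'}$.

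For $p=3$, the map $g_n$ has a period divisible by three, and hence positive entropy. This proves (a).

For $p=2$, suppose that infinitely many $g_n$ are not of finite type. By (F1), they have simple orbits $O_n$ whose depths tend to infinity and whose periods exceed the bound of Lemma 10 for $g_n$. By Lemma 1, a subsequence of the $O_n$ converges to a doubling set of $f$, which is one of the solenoids. For large $n$ in this subsequence, $O_n$ is an orbit of the corresponding system. This contradicts Lemma 10 and proves (b). ∎

**Proof of the Corollary.** Positive entropy is an open condition [M], and finite type is open by Lemma 1. The remaining maps have type $2^\infty$, and Theorem 1(a) applies to them. ∎

**Proof of Theorem 2.** Here $d\ge2$. Choose $R$ so that $|f(z)|\ge2|z|$ and $f'(z)\ne0$ for $|z|\ge R$. Let $\Theta:\mathbb R\to(-3R,3R)$ be a smooth increasing diffeomorphism equal to the identity on $[-2R,2R]$.

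The self-map $\Theta\circ f$ of $[-3R,3R]$ has no flat critical point. Its periodic orbits are those of $f$, together with orbits of period at most four in $\{|x|\ge R\}$. So it has type $2^\infty$.

The preceding proof gives polynomials $\lambda_n\to0$ of bounded degree such that $(\mathrm{id}+\lambda_n)\circ\Theta\circ f$ has, as we choose, either finite type or an orbit in $[-R,R]$ of period divisible by three. For large $n$, its periodic orbits in $[-R,R]$ are those of $(\mathrm{id}+\lambda_n)\circ f$ in $[-R,R]$.

Let $\chi$ be a smooth radial cutoff, equal to $1$ on $\{|z|\le R\}$ and supported in $\{|z|<3R/2\}$. Put $G_n=f+\chi\cdot(\lambda_n\circ f)$. For large $n$, this is a real-symmetric quasiregular map of degree $d$, with $|G_n(z)|\ge3|z|/2$ for $|z|\ge R$. Its Beltrami coefficient tends to zero uniformly and is supported in an annulus that each orbit visits at most once.

Pulling back the standard conformal structure from infinity gives an invariant symmetric Beltrami coefficient whose norm tends to zero. Let $h_n$ integrate it, fixing $0$ and $1$. Then $h_n\to\mathrm{id}$, and the maps $h_nG_nh_n^{-1}$ are real polynomials of degree $d$ converging to $f$. Their real periods are those of the orbits of $(\mathrm{id}+\lambda_n)\circ f$ in $[-R,R]$. This gives both approximations. ∎
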